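\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Regularity for the Signorini Problem in Finite Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an isotropic hyperelastic body, clamped along a component of its
boundary and in frictionless contact with a rigid obstacle, has a unique energy
minimizer under small loads, and that this minimizer is a $W^{2,p}$ solution
($3<p<4$) of the equilibrium equations with Signorini's conditions. The main step
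is a Calder\'on--Zygmund estimate for the linear Signorini problem, elliptic or
parabolic, for $2\le p<4$; it fails for $p=4$. We obtain it by running in $L^p$ the
semi-convexity method of L.~Caffarelli (1979), in the parabolic form used by
G.~Chatzigeorgiou (2019). This extends the $L^2$ theory of H.~Brezis (1972) and
D.~Kinderlehrer (1981) and complements the existence theorem of P.~G.~Ciarlet and
J.~Ne\v cas (1985).
\end{abstract}

\subjclass[2020]{35R35, 74B20, 74M15, 35B65, 35K85}
\keywords{Signorini problem; Finite elasticity; Calder\'on--Zygmund estimates;
Semi-convexity; Regularity of minimizers}

\maketitle

\section{Introduction}

This paper concerns a nonlinearly elastic body $\Omega\subset\R^3$ which may touch,
without friction, a rigid obstacle $\{\Psi<0\}$. At equilibrium the displacement $u$
and the contact pressure $m$ should satisfy
\begin{equation}\label{main_prob}
\begin{cases}
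-\dv W_F(X,I+Du)=f, & \text{in } \Omega\\
u=u_D, & \text{on } \Sigma_D\\
W_F(X,I+Du)\,\nu=m\,D\Psi(X+u), & \text{on } \Sigma\\
m\ge0,\quad \Psi(X+u)\ge0,\quad m\,\Psi(X+u)=0, & \text{on } \Sigma.
\end{cases}
\end{equation}
Here $W(X,F)$ is the stored energy of an isotropic material, $\nu$ is the outer
normal, and $\Sigma_D$, $\Sigma$ are complementary unions of components of
$\partial\Omega$. Formally, \eqref{main_prob} describes the minimizers of
$$E(u)=\int_\Omega W(X,I+Du)-f\cdot u$$
in
$$\mathcal K=\{u\in H^1(\Omega;\R^3):\ u=u_D \text{ on }\Sigma_D,\ \
\Psi(X+u)\ge0 \text{ on }\Sigma\}.$$
Our goal is to prove that this is really so when the loads are small. The
hypotheses on $\Omega$, $W$ and $\Psi$ are listed in subsection \ref{setup}. They
include no convexity, and they allow $W=+\infty$ for $\det F\le0$.

\begin{thm}\label{main}
Let $3<p<4$. There is $\eps_0>0$ such that, if
$\|f\|_{L^p(\Omega)}+\|u_D\|_{W^{2-1/p,p}(\Sigma_D)}\le\eps_0$, then $E$ has exactly
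one minimizer $u$ in $\mathcal K$. Moreover:
\begin{enumerate}
\item $u\in W^{2,p}(\Omega)\subset C^{1,1-3/p}(\overline\Omega)$, and there is
$m\in W^{1-1/p,p}(\Sigma)\subset C(\Sigma)$ such that \eqref{main_prob} holds;
\item $X\mapsto X+u(X)$ is an orientation preserving $C^1$ embedding of
$\overline\Omega$ into $\{\Psi\ge0\}$.
\end{enumerate}
\end{thm}

Contact with a rigid support is the mechanical problem from which the theory of
variational inequalities grew. In finite elasticity, Ciarlet and Ne\v cas \cite{CN}
used the methods of Ball \cite{Ball77} to find minimizers of polyconvex energies
under the contact constraint. They derived the equilibrium conditions assuming that
the minimizer is smooth. Whether minimizers are regular, or even satisfy the
Euler--Lagrange equations, is a basic open question of the subject \cite{Ball02}. For
contact problems, Euler--Lagrange equations have been obtained under growth
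conditions on $W$ \cite{Schuricht} and for second-gradient materials \cite{PH}, and
the linear Signorini problem has been derived as a variational limit \cite{MPT}.
Without contact, small loads are covered by a classical theory: the implicit function
theorem in $W^{2,p}$, $p>3$, gives an equilibrium \cite{Cia,Val}, and Zhang
\cite{Zhang} gave conditions under which it is the minimizer. We know of no such
result in the presence of an obstacle.

There are two difficulties in extending that theory. The contact conditions cannot
be linearized, and the $W^{2,p}$ estimate is false for $p\ge4$ already in linear
elasticity. We show that it is true for $p<4$, which leaves exactly the room needed in
three dimensions. Let $\C Z=\lambda(X)(\tr Z)I+\mu(X)(Z+Z^T)$ and consider
\begin{equation}\label{lin_prob}
\begin{cases}
-\dv(\C Du)=f, & \text{in }\Omega\\
u=u_D, & \text{on }\Sigma_D\\
(\C Du)\nu=h-m\nu, & \text{on }\Sigma\\
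m\ge0,\quad u\cdot\nu\le\varphi,\quad m(\varphi-u\cdot\nu)=0, & \text{on }\Sigma.
\end{cases}
\end{equation}

\begin{thm}\label{lame}
Let $\Omega\subset\R^n$, $n\ge2$, and $2\le p<4$. The solution of \eqref{lin_prob}
satisfies
\begin{multline*}
\|u\|_{W^{2,p}(\Omega)}+\|m\|_{W^{1-1/p,p}(\Sigma)}\\
\le C\big(\|f\|_{L^p(\Omega)}+\|u_D\|_{W^{2-1/p,p}(\Sigma_D)}
+\|h\|_{W^{1-1/p,p}(\Sigma)}+\|\varphi\|_{W^{2-1/p,p}(\Sigma)}\big)
\end{multline*}
whenever the right-hand side is finite, with $C=C(\Omega,\lambda,\mu,p)$.
\end{thm}

This rests on the corresponding estimate for the scalar thin obstacle problem in a
half-cylinder, which we prove in the parabolic case,
\begin{equation}\label{model}
\begin{cases}
\Delta w-w_t=f, & \text{in } Q_1^+\\
w\ge\varphi,\quad w_y\le0,\quad (w-\varphi)w_y=0, & \text{on } Q_1^*.
\end{cases}
\end{equation}

\begin{thm}\label{CZ}
Let $n\ge2$, $2\le p<4$, $f\in L^p(Q_1^+)$ and $\varphi\in W^{2,1}_p(Q_1^+)$. If
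$w\in W^{2,1}_2(Q_1^+)$ solves \eqref{model}, then $w\in W^{2,1}_p(Q_{1/2}^+)$ and
$$\|w\|_{W^{2,1}_p(Q_{1/2}^+)}\le C(n,p)\big(\|w\|_{L^1(Q_1^+)}+\|f\|_{L^p(Q_1^+)}
+\|\varphi\|_{W^{2,1}_p(Q_1^+)}\big).$$
\end{thm}

The case $p=2$ of these estimates is classical. It is due to Brezis \cite{Br72} for
scalar equations; see \cite{Kin} for elasticity and \cite{AU,DGPT} for the parabolic
problem. The function $\operatorname{Re}(x_1+iy)^{3/2}$ of Shamir \cite{Sha} shows that
Theorem \ref{CZ} fails for $p=4$, and the same holds for Theorem \ref{lame} (Remark
\ref{sharp}). For the scalar problem in the plane, $W^{2,p}$ regularity with $p<4$ has
been obtained when the contact set is a finite union of intervals \cite{CH}; see also
\cite{AN}. When the data vanish, integrability of the Hessian can also be read off from
the bounds of \cite{FS} on the size of the free boundary. For $f\in L^p$ no such
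description of the contact set is available. To our knowledge Theorems \ref{lame} and
\ref{CZ} are the first estimates with data in $L^p$ that reach the optimal exponent.

Much more is known in H\"older spaces. Caffarelli \cite{Caf} proved $C^{1,\alpha}$
regularity for the scalar problem, and the optimal exponent $1/2$ was found in
\cite{AC}. His method was carried over to linear parabolic equations in \cite{Ath},
to fully nonlinear elliptic equations in \cite{MS}, and to fully nonlinear parabolic
equations by Chatzigeorgiou \cite{Cha}. For the isotropic Lam\'e system,
$C^{1,\alpha}$ regularity is due to Kinderlehrer \cite{Kin} in the plane and to
Schumann \cite{Sch} in general. Optimal regularity was proved by Andersson \cite{And},
and by another method in \cite{RSh}.

Our starting point is the scheme of \cite{Caf,Cha}. There, comparison of a solution
with its translates gives one-sided bounds on second derivatives, these bounds drive
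an iteration near the free boundary, and once the flux is controlled one is left with
a Neumann problem. We follow this plan, but measure decay in $L^p$ along the boundary
instead of pointwise. The best pointwise rate is $r^{3/2}$, whereas $W^{2,p}$ requires
the average rate $r^{2-1/p}$. Semi-convexity makes up the difference. At small scales
a solution is nearly convex in the tangential variables, as has been exploited for
blow-ups in \cite{ACS,RS}. The $r$-neighborhood of the boundary of a convex set has
measure $O(r)$, so the average rate is almost $r^{3/2+1/p}$. This beats $r^{2-1/p}$
precisely when $p<4$. To transfer the decay to rough data we use a Campanato type
iteration for the distance from a cone of affine solutions. Unlike the free boundary,
this distance is stable under $L^1$ perturbations.

The plan of the paper is the following. Section 2 contains the notation, the
hypotheses and a comparison principle. In Section 3 we prove the semi-convexity
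bounds. Section 4 contains the iteration and the proof of Theorem \ref{CZ}. In
Section 5 we deduce Theorem \ref{lame}, using Schumann's reduction \cite{Sch} to a
scalar problem on the boundary. Theorem \ref{main} is proved in Section 6.

\section{Preliminaries}

\subsection{Notations}
We write $X=(x,y)\in\R^{n-1}\times\R$, and $P=(x,t)$ for points of the flat boundary
$\{y=0\}$ in space-time. We let $B_r^+(x_0)$ and $B_r^*(x_0)$ be the parts of the
ball of radius $r$ about $(x_0,0)$ that lie in $\{y>0\}$ and $\{y=0\}$. Our cylinders
are centered in time,
$$Q_r^+(P_0)=B_r^+(x_0)\times(t_0-r^2,t_0+r^2),\qquad
Q_r^*(P_0)=B_r^*(x_0)\times(t_0-r^2,t_0+r^2),$$
and the center is omitted if it is the origin. The space $W^{2,1}_p$ consists of the
functions with $w,Dw,D^2w,w_t\in L^p$. We set $[g]_S=(\fint_S|g|^p)^{1/p}$. Since
$P\in Q_r^*(P')$ if and only if $P'\in Q_r^*(P)$, Fubini's theorem gives
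\begin{equation}\label{fubini}
\|g\|_{L^p(Q_R^*)}\le\big\|P\mapsto[g]_{Q_r^*(P)}\big\|_{L^p(Q_{R+r}^*)}.
\end{equation}

\subsection{Problem Set-up}\label{setup}
We make the following assumptions.

\noindent$\bullet$ \textbf{Assumptions on} $\Omega$. The domain is bounded, connected
and smooth. Its boundary is the disjoint union of $\Sigma_D$ and $\Sigma$, each a
nonempty union of components. A rubber layer bonded to a rigid core is an example.
Such a separation is also needed in the theory without contact \cite{Cia}, because
$W^{2,p}$ regularity fails where displacement and traction conditions meet.

\noindent$\bullet$ \textbf{Assumptions on} $W$. The function
$W:\overline\Omega\times\R^{3\times3}\to[0,\infty]$ is Borel measurable, and smooth on
$\overline\Omega\times\{|F-I|\le r_0\}$ for some $r_0>0$. For some $c_0>0$,
\begin{equation}\label{W}
W(X,I)=0,\qquad W(X,F)\ge c_0\dist^2(F,SO(3)),\qquad W_{FF}(X,I)=\C,
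\end{equation}
with $\C$ of the form stated above. The last condition holds for every frame
indifferent isotropic material. Compressible neo-Hookean energies are admissible, and
so is the Saint Venant--Kirchhoff energy extended by $+\infty$ to $\det F\le0$. From
\eqref{W} we get $W_F(X,I)=0$, $\mu>0$ and $3\lambda+2\mu>0$. In Theorem \ref{lame} we
assume directly that $\lambda,\mu\in C^\infty(\overline\Omega)$, with $\mu>0$ and
$n\lambda+2\mu>0$ on $\overline\Omega$.

\noindent$\bullet$ \textbf{Assumptions on} $\Psi$. We assume that
$\Psi\in C^\infty(\R^3)$ has bounded second derivatives, that $|D\Psi|=1$ on
$\{\Psi=0\}$, and that $\Psi>0$ on $\overline\Omega\setminus\Sigma$. Nothing is assumed
about the set $\Sigma_0=\Sigma\cap\{\Psi=0\}$ where the unloaded body touches the
obstacle. Since $\Psi|_{\overline\Omega}$ is minimal on $\Sigma_0$,
\begin{equation}\label{tangent}
D\Psi+\nu=0\quad\text{on }\Sigma_0.
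\end{equation}

In Sections 2--4, a \emph{solution with right-hand side} $f$ in a half-cylinder is a
function $w\in W^{2,1}_2$ satisfying \eqref{model} there almost everywhere, with
$\varphi=0$. It is \emph{homogeneous} if $f=0$. A \emph{supersolution} is a caloric
function $\psi\in W^{2,1}_2$ with $\psi\ge0$ and $\psi_y\le0$ on the flat boundary.

We use two classical results of Brezis. First, suppose that $v\in H^1(\R^n_+)$,
$\Delta v\in L^2$, and that on $\{y=0\}$ we have $v\ge0$, $v_y\le0$ in $H^{-1/2}$ and
$\langle v_y,v\rangle=0$. Then tangential difference quotients give, as in \cite{Br72},
\begin{equation}\label{H2}
\|D^2v\|_{L^2(\R^n_+)}\le C\|\Delta v\|_{L^2(\R^n_+)}.
\end{equation}
Second, let $D_0=\R^n_+\times(-4,4)$ and $g\in L^2(D_0)$. Then there is a solution $v$
in $D_0$ with right-hand side $g$ and zero initial value, and
\begin{equation}\label{W212}
\|v\|_{W^{2,1}_2(D_0)}\le C\|g\|_{L^2(D_0)}.
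\end{equation}
Indeed, \cite[Theorem 3.6]{Br73} applied to the Dirichlet energy on the cone
$\{v\ge0\text{ on }y=0\}$ gives a solution with $\|v_t\|_{L^2}\le\|g\|_{L^2}$, and
\eqref{H2} applies at almost every time.

\subsection{Comparison Principle}

\begin{prop}\label{comparison}
Let $v$ be a homogeneous solution and $\psi$ a supersolution in a half-cylinder.
The even extension in $y$ of $(v-\psi)^+$ is a weak subsolution of the heat equation.
In particular, if the half-cylinder is $Q_R^+$ and $r<R$, then
$$\sup_{Q_r^+}(v-\psi)^+\le C(n,r,R)\,\|(v-\psi)^+\|_{L^1(Q_R^+)}.$$
If $\psi$ is a homogeneous solution too, the same holds for $|v-\psi|$.
\end{prop}

\begin{proof}
Let $z=v-\psi$. At boundary points where $z>0$ we have $v>0$, so $v_y=0$ and
$z_y\ge0$. Let $\beta(s)=\min\{s^+/\eps,1\}$ and let $\zeta\ge0$ be a test function in
the full cylinder. Testing the equation with $\zeta\beta(z)$ gives
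$$\int_{\{y>0\}}\beta(z)\,(z_t\zeta+Dz\cdot D\zeta)\le-\int_{\{y=0\}}z_y\,\zeta\beta(z)\le0.$$
Let $\eps\to0$. The supremum bound is the mean value inequality for subcaloric
functions.
\end{proof}

\begin{lemma}\label{replacement}
\begin{enumerate}
\item[(a)] A homogeneous solution $v$ in $Q_1^+$ satisfies, for $r<1$,
$$\|v\|_{W^{2,1}_2(Q_r^+)}\le C(n,r)\|v\|_{L^1(Q_1^+)}.$$
\item[(b)] If $w$ is a solution in $Q_2^+$ with right-hand side $f$, there is a
homogeneous solution $v$ in $Q_1^+$ with
$\|w-v\|_{L^1(Q_1^+)}\le8\|f\|_{L^1(Q_2^+)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v,\tilde v$ be solutions in $D_0$ with zero initial values and right-hand sides
$g,\tilde g$. Test the difference of the equations with a Lipschitz approximation of
$\operatorname{sign}(v-\tilde v)$. The boundary term has the good sign, as above, so
\begin{equation}\label{L1}
\|v-\tilde v\|_{L^1(D_0)}\le8\|g-\tilde g\|_{L^1(D_0)}.
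\end{equation}
In particular such solutions are unique. Now let $0\le\zeta\le1$ be a cut-off function
which is radial in $X$, so that $\zeta_y=0$ on $\{y=0\}$. If $w$ is a solution with
right-hand side $f$ near the support of $\zeta$, then $\zeta w$ is a solution in $D_0$
with right-hand side $\zeta f+g$, where $g=2D\zeta\cdot Dw+(\Delta\zeta-\zeta_t)w$.

For (a), take $w=v$ and apply \eqref{W212} to $\zeta v$. The norm $\|g\|_{L^2}$ is
controlled by Caccioppoli's inequality, which holds because $vv_y=0$ on the boundary,
and by Proposition \ref{comparison} with $\psi=0$. For (b), take $\zeta$ supported in
$Q_2$ and equal to $1$ in $Q_1$, and let $v$ be the solution in $D_0$ with right-hand
side $g$. It is homogeneous in $Q_1^+$, and \eqref{L1} compares it with $\zeta w$.
\end{proof}

\section{Semi-convexity properties}

The next proposition is the local form, for the heat operator, of the bounds on which
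\cite{Caf,Cha} are built. The bound on $v_t$ is due to Petrosyan and Zeller \cite{PZ}.
We include the short proof.

\begin{prop}\label{semiconvexity}
Let $v$ be a homogeneous solution in $Q_1^+$ with $\|v\|_{L^1(Q_1^+)}\le1$. Then, with
$C=C(n)$, the following hold in $Q_{3/4}^+$:
\begin{enumerate}
\item[(A)] $|v|,\ |D_xv|,\ |v_t|\le C$;
\item[(B)] $v_{ee}\ge-C$ for every unit vector $e$ tangent to $\{y=0\}$;
\item[(C)] $v_{yy}\le C$ and $|v_y|\le C$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove (A) and (B) in $Q_{7/8}^+$. Translates of $v$ in $x$ or $t$ by a small
amount $s$ are homogeneous solutions in $Q_{15/16}^+$. By Lemma \ref{replacement}(a)
they differ from $v$ by at most $C|s|$ in $L^1(Q_{15/16}^+)$. Thus Proposition
\ref{comparison} gives (A). Next,
$$\psi(X,t)=\tfrac12\big(v(X+se,t)+v(X-se,t)\big)$$
is a supersolution, and $\|v-\psi\|_{L^1(Q_{15/16}^+)}\le Cs^2$ by Lemma
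\ref{replacement}(a). Hence $v-\psi\le Cs^2$ in $Q_{7/8}^+$, which is (B).

The equation now gives $v_{yy}=v_t-\Delta_xv\le C$ in $Q_{7/8}^+$. Since $v_y\le0$ on
$\{y=0\}$, it follows that $v_y\le C$. Finally, in $Q_{3/4}^+$ we have
$v(x,y+\frac18,t)-v(x,y,t)\le\frac18v_y(x,y,t)+C$, so $v_y\ge-C$.
\end{proof}

Consequently, a sequence of homogeneous solutions that is bounded in $L^1(Q_1^+)$ has
a subsequence converging uniformly in $Q_{3/4}^+$ and weakly in
$W^{2,1}_2(Q_{3/4}^+)$. The traces of the normal derivatives converge weakly in $L^2$,
so the limit is a homogeneous solution.

\section{The model problem}

Throughout this section we fix $2\le p<4$ and exponents $\kappa,\kappa'$ with
\begin{equation}\label{kappa}
2-\frac1p<\kappa<\kappa'<\frac32+\frac1p.
\end{equation}
Note that $\frac32<\kappa<\kappa'<2$. Constants depend only on $n,p,\kappa,\kappa'$
unless stated otherwise. For $P_0=(x_0,t_0)$ consider the cone
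$$\mathcal A_r(P_0)=\{a+b\cdot(x-x_0):\ b\in\R^{n-1},\ 2r|b|\le a\}\cup\{-cy:\ c\ge0\}.$$
Its elements are homogeneous solutions in $Q_r^+(P_0)$. We define the \emph{excess}
$$J_w(P_0,r)=\inf_{\ell\in\mathcal A_r(P_0)}\fint_{Q_r^+(P_0)}|w-\ell|.$$
It is positively homogeneous in $w$ and is invariant under parabolic changes of
scale. Moreover
\begin{equation}\label{Jlip}
J_w(P_0,r)\le\fint_{Q_r^+(P_0)}|w|,\qquad
|J_w(P_0,r)-J_v(P_0,r)|\le\fint_{Q_r^+(P_0)}|w-v|.
\end{equation}

We first estimate the excess away from the free boundary (Lemmata \ref{smooth} and
\ref{alternative}) and for convex solutions (Lemma \ref{convex}). Semi-convexity then
gives its decay for all homogeneous solutions (Proposition \ref{decay}).

\begin{lemma}\label{smooth}
Let $v$ be a homogeneous solution with $|D^2v|+|v_t|\le K$ in $Q_{2r}^+(P_0)$. Assume
that $v\equiv0$ or $v_y\equiv0$ on $Q_{2r}^*(P_0)$. Then $J_v(P_0,r)\le CKr^2$.
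\end{lemma}

\begin{proof}
In the first case take $\ell=v_y(P_0)y$. In the second case let $a=v(P_0)$ and
$b=D_xv(P_0)$. If $b\ne0$, then
$0\le v(x_0-2rb/|b|,0,t_0)\le a-2r|b|+2Kr^2$. Hence, whether or not $b=0$, the
function $\ell=a+2Kr^2+b\cdot(x-x_0)$ belongs to $\mathcal A_r(P_0)$. In both cases
$|v-\ell|\le CKr^2$ in $Q_r^+(P_0)$ by Taylor's formula.
\end{proof}

\begin{lemma}\label{alternative}
There are constants $A$ and $C$ such that every homogeneous solution $v$ in $Q_1^+$
with $J_v(0,1)\le1$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $\fint_{Q_1^+}|v|\le A$;
\item[(ii)] $J_v(P,r)\le Cr^2$ for all $P\in Q_{1/4}^*$ and $r\le1/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\ell\in\mathcal A_1(0)$ with $\fint_{Q_1^+}|v-\ell|\le2$. By Proposition
\ref{comparison}, $|v-\ell|\le C_1$ in $Q_{3/4}^+$. Assume that (i) fails, so that
$\sup_{Q_1^+}|\ell|\ge A-2$. We take $A$ large in terms of $C_1$ and $n$.

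\noindent\emph{Case 1: $\ell=a+b\cdot x$.} Here $a/2\le\ell\le3a/2$, so
$v\ge(A-2)/3-C_1>0$ in $Q_{3/4}^+$. Thus $v_y=0$ on $Q_{3/4}^*$.

\noindent\emph{Case 2: $\ell=-cy$.} Here $c\ge A-2$. For $P_0\in Q_{5/8}^*$ we use a
paraboloid as in \cite{Caf,Cha},
$$\psi=64C_1\Big(|x-x_0|^2+y^2+t_0-t-\big(n+\tfrac12\big)y^2\Big).$$
It is a supersolution in $B_{1/8}^+(x_0)\times(t_0-\frac1{64},t_0)$. On the bottom and
on the curved side of this set,
$$\psi\ge C_1-64C_1\big(n+\tfrac12\big)y^2\ge C_1-cy\ge v.$$
Proposition \ref{comparison} and the maximum principle give $v(P_0)\le\psi(P_0)=0$.
Thus $v=0$ on $Q_{5/8}^*$.

In either case $v-\ell$ extends, by even or odd reflection, to a caloric function in
$Q_{5/8}$ bounded by $C_1$. So $|D^2v|+|v_t|\le C$ in $Q_{1/2}^+$, and Lemma
\ref{smooth} gives (ii).
\end{proof}

\begin{lemma}\label{convex}
Let $v$ be a homogeneous solution in $Q_{3/4}^+$ which does not depend on $t$, is
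convex in $x$, and satisfies $|v|\le1$. Then
$[J_v(\cdot,\theta)]_{Q_{1/4}^*}\le C\theta^{\kappa'}$ for $0<\theta\le1/16$.
\end{lemma}

\begin{proof}
By the optimal regularity theorem for the stationary problem (\cite{AC}; see also
\cite[Chapter 9]{PSU}), the norm of $v$ in $C^{1,1/2}(\overline{B}{}_{5/8}^+)$ is at
most $C$. The set $\Delta^*=\{x\in\overline B{}^*_{5/8}:v(x,0)=0\}$ is compact and
convex, possibly empty. Let $\Gamma$ be its boundary in $\R^{n-1}$ and
$\delta(x)=\min\{\dist(x,\Gamma),1/4\}$. We claim that
\begin{equation}\label{pointwise}
J_v(P,\theta)\le C\theta^2(\theta+\delta(x))^{-1/2}\qquad\text{for }P=(x,t)\in Q_{1/4}^*.
\end{equation}

If $\delta=\delta(x)\ge4\theta$, then $B_\delta^*(x)$ lies either in $\Delta^*$ or in
its complement. The difference between $v$ and its first order Taylor polynomial at
$(x,0)$ is at most $C\delta^{3/2}$ in $B_\delta^+(x)$, and it extends harmonically by
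odd or even reflection. So $|D^2v|\le C\delta^{-1/2}$ in $B_{\delta/2}^+(x)$, and Lemma
\ref{smooth} gives \eqref{pointwise}.

If $\delta<4\theta$, there is $x_1\in\Gamma\cap B_{1/2}^*$ with $|x-x_1|<4\theta$. The
function $v(\cdot,0)$ attains its minimum $0$ at $x_1$, and $x_1$ is a limit of points
where $v>0$ and hence $v_y=0$. So $v$ and $Dv$ vanish at $(x_1,0)$, and
$|v|\le C\theta^{3/2}$ in $B_\theta^+(x)$. This proves \eqref{pointwise}.

It follows that $J_v(P,\theta)\le C\theta^{\kappa'}\delta(x)^{3/2-\kappa'}$. Since
$\Gamma$ is the boundary of a convex subset of the unit ball,
$|\{x\in B_{1/4}^*:\delta(x)<s\}|\le C(n)s$ for all $s>0$. By \eqref{kappa} we have
$p(\kappa'-3/2)<1$, so $\delta^{3/2-\kappa'}$ has bounded norm in $L^p(B_{1/4}^*)$.
\end{proof}

\begin{lemma}\label{onestep}
There are $\theta\in(0,1/16]$ and $C$ with the following property. If $v$ is a
homogeneous solution in $Q_1^+$, and $|v_t|\le\eps$, $v_{ee}\ge-\eps$ there for all
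tangential unit vectors $e$, then
$$[J_v(\cdot,\theta)]_{Q_{1/4}^*}\le\theta^\kappa J_v(0,1)+C\eps.$$
\end{lemma}

\begin{proof}
By Proposition \ref{semiconvexity}, alternative (i) of Lemma \ref{alternative} implies
$|v|\le A'$ in $Q_{3/4}^+$ for a fixed constant $A'$. Let $C_2$ be larger than the
constant in alternative (ii) and than $A'$ times the constant in Lemma \ref{convex}.
Fix $\theta\le1/16$ with $C_2\theta^{\kappa'}\le\theta^\kappa$.

We claim that there is $\eps_1>0$ such that $J_v(0,1)\le1$ and $\eps\le\eps_1$ imply
$[J_v(\cdot,\theta)]_{Q_{1/4}^*}\le C_2\theta^{\kappa'}$. Otherwise there are
counterexamples $v_j$ with $\eps_j\to0$. They violate (ii), so they satisfy (i). By
Section 3 a subsequence converges uniformly in $Q_{3/4}^+$ to a homogeneous solution
$v$, which is independent of $t$, convex in $x$ and bounded by $A'$. By \eqref{Jlip},
$[J_v(\cdot,\theta)]_{Q_{1/4}^*}\ge C_2\theta^{\kappa'}$. This contradicts Lemma
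\ref{convex}. The lemma follows by applying the claim to $v/s$, for any
$s>J_v(0,1)+\eps/\eps_1$.
\end{proof}

\begin{prop}\label{decay}
Every homogeneous solution $v$ in $Q_1^+$ satisfies
$$[J_v(\cdot,r)]_{Q_{1/4}^*}\le C_3\,r^\kappa J_v(0,1)\qquad\text{for }0<r\le1/8.$$
\end{prop}

\begin{proof}
By homogeneity it is enough to prove the bound $C_3r^\kappa$ when $J_v(0,1)\le1$. By
Lemma \ref{alternative} we may assume $\fint_{Q_1^+}|v|\le A$. Then $|v|,|v_t|\le C$
and $v_{ee}\ge-C$ in $Q_{3/4}^+$, by Proposition \ref{semiconvexity}.

Let $\rho\le1/8$ and $P\in Q_{1/4+\rho}^*$. After rescaling $Q_\rho^+(P)$ to $Q_1^+$,
Lemma \ref{onestep} applies with $\eps=C\rho^2$. It gives
$$[J_v(\cdot,\theta\rho)]_{Q_{\rho/4}^*(P)}\le\theta^\kappa J_v(P,\rho)+C\rho^2.$$
Set $\Theta(\rho)=\rho^{-\kappa}\|J_v(\cdot,\rho)\|_{L^p(Q_{1/4+\rho}^*)}$. Take the
$L^p$ norm in $P$ and use \eqref{fubini}, noting that $\theta\rho+\rho/4\le\rho$. We
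obtain $\Theta(\theta\rho)\le\Theta(\rho)+C\rho^{2-\kappa}$. Since $\kappa<2$ and
$\Theta\le C$ on $[\theta/8,1/8]$, iteration shows that $\Theta$ is bounded on $(0,1/8]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CZ}]
The function $2\varphi(x,y/2,t)-\varphi(x,y,t)$ equals $\varphi$ on $Q_1^*$ and has zero
normal derivative there. Subtracting it from $w$ we may assume $\varphi=0$. Extend $f$
by zero and set
$$g(y)=\|f(\cdot,y,\cdot)\|_{L^p(\R^{n-1}\times\R)},\qquad
\bar g(\rho)=\frac1\rho\int_0^{2\rho}g,\qquad
\Theta(\rho)=\rho^{-2}\|J_w(\cdot,\rho)\|_{L^p(Q_{1/2+\rho}^*)}.$$
Hardy's inequality gives $\|\bar g\|_{L^p(0,\infty)}\le C\|f\|_{L^p}$.

\noindent\textbf{Step 1.} We bound $\Theta$ in $L^p(0,1/8)$. Let $\rho,\tau\le1/8$ and
$P\in Q_{1/2+\rho}^*$. After rescaling $Q_{2\rho}^+(P)$ to $Q_2^+$, we apply Proposition
\ref{decay} to the function $v$ of Lemma \ref{replacement}(b). With \eqref{Jlip} this gives
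$$[J_w(\cdot,\tau\rho)]_{Q_{\rho/4}^*(P)}\le C_3\tau^\kappa J_w(P,\rho)
+C\tau^{-n-2}\rho^2\fint_{Q_{2\rho}^+(P)}|f|.$$
By Minkowski's inequality, the $L^p$ norm in $P$ of the last average is at most
$C\bar g(\rho)$. So \eqref{fubini} yields
$$\Theta(\tau\rho)\le C_3\tau^{\kappa-2}\Theta(\rho)+C\tau^{-n-4}\bar g(\rho).$$
Since $\kappa>2-1/p$, we can fix $\tau$ with $C_3\tau^{\kappa-2+1/p}\le1/2$. Then, for
$0<a<\tau/8$,
$$\|\Theta\|_{L^p(\tau a,\tau/8)}\le\tfrac12\|\Theta\|_{L^p(a,1/8)}+C\|f\|_{L^p}.$$
Also $\Theta(\rho)\le C\rho^{-n-4}\|w\|_{L^1}$. This shows that
$\|\Theta\|_{L^p(a,1/8)}$ is finite and that
$\|\Theta\|_{L^p(\tau/8,1/8)}\le C\|w\|_{L^1}$. Adding the last two estimates, absorbing
and letting $a\to0$, we get
\begin{equation}\label{Theta}
\|\Theta\|_{L^p(0,1/8)}\le C\big(\|w\|_{L^1}+\|f\|_{L^p}\big).
\end{equation}

\noindent\textbf{Step 2.} We carry \eqref{Theta} into the interior. Let
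$U=|D^2w|+|w_t|$ and
\begin{align*}
S&=\{(x,t)\in Q_{\rho/4}^*(P),\ \rho/4<y<\rho/2\},\\
S'&=\{(x,t)\in Q_{\rho/2}^*(P),\ \rho/8<y<3\rho/4\}.
\end{align*}
Then $S\Subset S'\subset Q_\rho^+(P)$. The interior $L^p$ estimate for the heat equation,
applied to $w-\ell$ for $\ell\in\mathcal A_\rho(P)$, gives
$$[U]_S\le C[f]_{S'}+C\rho^{-2}J_w(P,\rho).$$
Raising this to the power $p$ and integrating over $P\in Q_{1/2+\rho}^*$, we find
$$\frac1\rho\int_{\rho/4}^{\rho/2}\int_{Q_{1/2}^*}U^p\,dx\,dt\,dy
\le\frac C\rho\int_{\rho/8}^{3\rho/4}g^p\,dy+C\Theta(\rho)^p.$$
Integrate over $0<\rho<1/8$ and use \eqref{Theta}. This bounds $U$ in
$L^p(Q_{1/2}^+\cap\{y<1/32\})$. The rest of $Q_{1/2}^+$ is covered by the interior
estimate, and the norms of $w$ and $Dw$ follow by interpolation.
\end{proof}

\section{The linear contact problem}

We now pass from the flat scalar problem to \eqref{lin_prob}. We use that a
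pseudodifferential operator of order $j$ maps the Besov space $B^s_{q,q}$ to
$B^{s-j}_{q,q}$, with norm controlled by finitely many seminorms of its symbol
\cite[Chapter 6]{Tri}. Recall that $B^s_{q,q}=W^{s,q}$ when $s$ is not an integer.

Let $d=n-1$ and $\Lambda=(1-\Delta)^{1/2}$ on $\R^d$. For $g\in H^{-1/2}(\R^d)$ let
$w=\mathcal S(g)\in H^{1/2}(\R^d)$ be the unique solution of
$$w\ge0,\qquad\Lambda w-g\ge0,\qquad\langle\Lambda w-g,w\rangle=0.$$
This is the projection of $\Lambda^{-1}g$ onto the nonnegative functions in $H^{1/2}$, so
$\mathcal S:H^{-1/2}\to H^{1/2}$ is $1$-Lipschitz. Set
$$\mathcal X_q=W^{2-1/q,q}(\R^d)\cap H^{3/2}(\R^d),\qquad
\mathcal Y_q=W^{1-1/q,q}(\R^d)\cap H^{1/2}(\R^d).$$

\begin{lemma}\label{flat}
If $2\le q<4$, then $\|\mathcal S(g)\|_{\mathcal X_q}\le C(n,q)\|g\|_{\mathcal Y_q}$.
\end{lemma}

\begin{proof}
By the trace theorem there is $G\in W^{2,q}\cap H^2(\R^n_+)$, with norm at most
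$C\|g\|_{\mathcal Y_q}$, such that $G=0$ and $-G_y=g$ on $\{y=0\}$. Let $w=\mathcal S(g)$
and $V=e^{-y\Lambda}w-G$. Then
$$-\Delta V+V=\Delta G-G=:k\in L^2\cap L^q(\R^n_+),$$
and $V=w$, $-V_y=\Lambda w-g$ on $\{y=0\}$. By \eqref{H2}, $V\in H^2(\R^n_+)$. So $V$ is a
time-independent solution with right-hand side $V-k$.

Let $s\in\{2,q\}$ and test with $V\min\{|V|,j\}^{s-2}$. The boundary term vanishes because
$VV_y=0$. Letting $j\to\infty$ gives $\|V\|_{L^s}\le\|k\|_{L^s}$. Now apply Theorem
\ref{CZ} in unit half-balls and the interior estimate away from the boundary, and sum
over a cover with bounded overlap. We obtain $\|V\|_{W^{2,s}}\le C\|k\|_{L^s}$. It
remains to take traces.
\end{proof}

\begin{prop}\label{manifold}
Let $\Sigma$ be a closed manifold of dimension $d$. Let $L$ be a classical
pseudodifferential operator of order one on $\Sigma$ which preserves real functions and
has principal symbol $|\xi|_{\mathfrak g}$, for a Riemannian metric $\mathfrak g$. Let
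$2\le p<4$ and $k\in W^{1-1/p,p}(\Sigma)$. Suppose that $w\in H^{1/2}(\Sigma)$ and
$m=Lw-k$ satisfy $w\ge0$, $m\ge0$ and $\langle m,w\rangle=0$. Then
$$\|w\|_{W^{2-1/p,p}(\Sigma)}\le C\big(\|k\|_{W^{1-1/p,p}(\Sigma)}+\|w\|_{H^{1/2}(\Sigma)}\big).$$
\end{prop}

\begin{proof}
We claim that, for $2\le q\le p$, if $w\in W^{1-1/q,q}$ then
\begin{equation}\label{gain}
\|w\|_{W^{2-1/q,q}}\le C\big(\|k\|_{W^{1-1/q,q}}+\|w\|_{W^{1-1/q,q}}\big).
\end{equation}
This suffices. Indeed, we may start with $q=2$. We have
$W^{1-1/p,p}(\Sigma)\subset W^{1-1/q,q}(\Sigma)$, and
$W^{2-1/q,q}(\Sigma)\subset W^{1-1/\tilde q,\tilde q}(\Sigma)$ for finite $\tilde q$ with
$1/\tilde q\ge1/q-1/n$. So we reach $q=p$ in finitely many steps.

Fix a point of $\Sigma$ and coordinates centered there with $\mathfrak g(0)=I$. Dilate
them by the factor $1/\rho$, with $\rho$ small. In the new coordinates $\rho L$ has
principal symbol $|\xi|_{\mathfrak g(\rho x)}$ on $B_3$. Take cut-off functions
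$0\le\eta,\chi\le1$, with $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$ and
$\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Let $T$ be the operator on $\R^d$ with
symbol
$$\chi(x)\Big((1+|\xi|^2_{\mathfrak g(\rho x)})^{1/2}-(1+|\xi|^2)^{1/2}\Big).$$
As $\rho\to0$ this symbol tends to zero in $S^1_{1,0}$. Hence we can fix $\rho$ so that
$$\|T\|_{H^{1/2}\to H^{-1/2}}\le\tfrac12,\qquad
C(n,q)\|T\|_{\mathcal X_q\to\mathcal Y_q}\le\tfrac12,$$
where $C(n,q)$ is the constant of Lemma \ref{flat}.

Consider $Rw=(\Lambda+T)(\eta w)-\rho\eta Lw$. The two terms have the same principal
symbol, so $R$ has order zero on $B_3$. Outside $B_2$ we have $Rw=\Lambda(\eta w)$, which
is given there by a smooth, rapidly decreasing kernel. So $g=Rw+\rho\eta k$ has norm in
$\mathcal Y_q$ bounded by the right-hand side of \eqref{gain}. Moreover
$$\Lambda(\eta w)-\big(g-T(\eta w)\big)=\rho\eta m\ge0.$$
For every smooth $0\le\zeta\le1$ we have
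$0\le\langle m,\zeta w\rangle\le\langle m,w\rangle=0$. Therefore
$\langle\eta m,\eta w\rangle=0$, and $\eta w$ is a fixed point of the map
$v\mapsto\mathcal S(g-Tv)$.

This map is a contraction of $H^{1/2}(\R^d)$, so its iterates starting from $0$ converge
to $\eta w$. By Lemma \ref{flat} and induction, all the iterates have norm at most
$2C(n,q)\|g\|_{\mathcal Y_q}$ in $\mathcal X_q$. The same bound then holds for $\eta w$.
A finite cover of $\Sigma$ gives \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lame}]
Let $\mathcal V=\{v\in H^1(\Omega;\R^n):v=0\text{ on }\Sigma_D\}$. By Korn's inequality
the form $\int_\Omega\C Du:Dv$ is coercive on $\mathcal V$. Let $u^0$ solve the first
three equations of \eqref{lin_prob} with $m=0$. Since $\Sigma_D$ and $\Sigma$ are disjoint
closed sets, the linear theory \cite{ADN} bounds $u^0$ in $W^{2,p}(\Omega)$ by the data.

For $m\in H^{-1/2}(\Sigma)$ let $u^m\in\mathcal V$ solve $\dv(\C Du^m)=0$ with
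$(\C Du^m)\nu=m\nu$ on $\Sigma$, and set $\mathcal Nm=u^m\cdot\nu|_\Sigma$. Then
$\mathcal N:H^{-1/2}\to H^{1/2}$ is symmetric, and
$$\langle m,\mathcal Nm\rangle=\int_\Omega\C Du^m:Du^m\ge c\|m\|^2_{H^{-1/2}}.$$
With $u=u^0-u^m$ and $\psi=\varphi-u^0\cdot\nu$, problem \eqref{lin_prob} becomes
\begin{equation}\label{reduced}
m\ge0,\qquad w:=\mathcal Nm+\psi\ge0,\qquad\langle m,w\rangle=0.
\end{equation}
This coercive variational inequality has a unique solution. Solutions for two sets of
data satisfy $\langle m-m',w-w'\rangle\le0$, so that
$\|m-m'\|_{H^{-1/2}}\le C\|\psi-\psi'\|_{H^{1/2}}$. Writing
$\mathcal F(v)=\int_\Omega f\cdot v+\int_\Sigma h\cdot v$, we conclude that
\begin{equation}\label{stability}
\|u-u'\|_{H^1}+\|m-m'\|_{H^{-1/2}}\le
C\big(\|\mathcal F-\mathcal F'\|_{\mathcal V^*}+\|u_D-u_D'\|_{H^{1/2}}
+\|\varphi-\varphi'\|_{H^{1/2}}\big).
\end{equation}

By the theory of elliptic boundary problems (\cite{See}; see \cite{Sch} for the Lam\'e
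system), $\mathcal N$ is a classical pseudodifferential operator of order $-1$. Its
principal symbol is given by the half-space problem with frozen coefficients. To compute
it we use the classical representation by a harmonic potential $\phi$ in $\{y>0\}$,
\begin{equation}\label{love}
u=-\gamma D\phi-yD\phi_y+(1+2\gamma)\phi_ye_n,\qquad\gamma=\frac\mu{\lambda+\mu}.
\end{equation}
Here $\dv u=2\gamma\phi_{yy}$ and $\Delta u=-2D\phi_{yy}$, so $u$ solves the Lam\'e
system. On $\{y=0\}$, where $\nu=-e_n$, one finds
$$u\cdot\nu=-(1+\gamma)\phi_y,\qquad(\C Du)\nu=2\mu\phi_{yy}\,\nu.$$
Taking $\phi=e^{ix\cdot\xi-y|\xi|}$ shows that the principal symbol of $\mathcal N$ is
$(1+\gamma)/(2\mu|\xi|)$.

Thus $L=\mathcal N^{-1}$ is a classical operator of order one, and its principal symbol
is the length of $\xi$ in a metric conformal to that of $\Sigma$. By \eqref{reduced},
$m=Lw-L\psi$, where $L\psi\in W^{1-1/p,p}(\Sigma)$. Proposition \ref{manifold} and
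\eqref{stability} bound $w$ in $W^{2-1/p,p}$, and hence $m$ in $W^{1-1/p,p}$, by the
data. The pressure is now a known Neumann datum, and \cite{ADN} bounds $u^m$ in
$W^{2,p}(\Omega)$.
\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{lame} fails for $p=4$. Take constant coefficients and
$\phi=\frac25\operatorname{Im}(x_1+iy)^{5/2}$ in \eqref{love}. On $\{y=0\}$ we get
$u\cdot\nu=-(1+\gamma)(x_1^+)^{3/2}$ and $m=3\mu(x_1^-)^{1/2}$. Multiplying $u$ by a
cut-off function gives a solution of \eqref{lin_prob} in a domain with a flat piece of
boundary, with $\varphi=0$, $u_D=0$, $f\in L^\infty$ and $h\in C^1$. But near the origin
$D^2u$ is homogeneous of degree $-1/2$ in $(x_1,y)$, so it is not in $L^4$.
\end{remark}

\section{Regularity of the minimizer}

Let $n=3$ and $3<p<4$. We first construct a solution of \eqref{main_prob} (Lemma
\ref{existence}), and then show that it has less energy than every other element of
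$\mathcal K$.

\begin{lemma}\label{existence}
For every $\omega_0>0$ there is $\eps_0>0$ such that, if
$\|f\|_{L^p}+\|u_D\|_{W^{2-1/p,p}}\le\eps_0$, then \eqref{main_prob} has a solution
$(u,m)\in W^{2,p}(\Omega)\times W^{1-1/p,p}(\Sigma)$ with
$\|u\|_{C^1(\overline\Omega)}+\|m\|_{C(\Sigma)}\le\omega_0$.
\end{lemma}

\begin{proof}
The initial gap $\Psi|_\Sigma$ is not small, so we work with two norms,
$$\|(u,m)\|_{\rm s}=\|u\|_{W^{2,p}}+\|m\|_{W^{1-1/p,p}},\qquad
\|(u,m)\|_{\rm w}=\|u\|_{H^1}+\|m\|_{H^{-1/2}}.$$
For $M,\delta>0$ to be chosen, let
$\mathcal B=\{\|(u,m)\|_{\rm s}\le M,\ \|(u,m)\|_{\rm w}\le\delta\}$. This set is convex,
and compact for $\|\cdot\|_{\rm w}$. Since $p>3$, it is also compact in
$C^1(\overline\Omega)\times C(\Sigma)$. Hence, for fixed $M$,
$$\omega:=\sup_{\mathcal B}\big(\|u\|_{C^1}+\|m\|_{C}\big)\to0\qquad\text{as }\delta\to0.$$
We will have $\omega\le\min\{r_0,1\}$. Constants $C$ below do not depend on $M$, $\delta$
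or the parameter $\eta$ introduced next, while $C_\eta$ may depend on $\eta$.

\noindent\textbf{Step 1.} \emph{The nonlinear terms.} Write
$W_F(X,I+Z)=\C Z+N(X,Z)$. Then $|N|+|N_X|\le C|Z|^2$ and $|N_Z|\le C|Z|$. So for
$(\bar u,\bar m)\in\mathcal B$,
\begin{equation}\label{N}
\|N(\cdot,D\bar u)\|_{W^{1,p}}\le C\omega M,\qquad
\|N(\cdot,D\bar u)\|_{L^2}\le C\omega\delta.
\end{equation}

Let $b=D\Psi+\nu$ on $\Sigma$. Fix $\chi_0\in C_c^\infty(B_2)$ with $0\le\chi_0\le1$ and
$\chi_0=1$ on $B_1$. For small $\eta>0$ put $\chi=\chi_0(b/\eta)$. Then
$|\chi b|\le2\eta$, and the Lipschitz constant of $\chi b$ is bounded independently of
$\eta$. Therefore $\|\chi b\|_{C^{3/4}}\le C\eta^{1/4}$. By \eqref{tangent} and
compactness,
\begin{equation}\label{gap}
\Psi\ge c_\eta>0\qquad\text{on }\Sigma\cap\{|b|\ge\eta\}\supset\{\chi<1\}.
\end{equation}
Define, for $X\in\Sigma$ and $\xi\in\R^3$,
$$G(X,\xi)=\chi(X)\big(\Psi(X+\xi)-\Psi(X)+\xi\cdot\nu(X)\big).$$
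Then $G(X,0)=0$ and $G_\xi(X,\xi)=\chi b+\chi\,(D\Psi(X+\xi)-D\Psi(X))$. So, for
$0\le s\le1$,
$$\|G_\xi(\cdot,s\bar u)\|_{C^{3/4}(\Sigma)}\le\beta:=C\eta^{1/4}+C_\eta\omega.$$
Multiplication by a $C^{3/4}$ function is bounded on $H^{\pm1/2}(\Sigma)$ and, as
$1-1/p<3/4$, on $W^{1-1/p,p}(\Sigma)$. We also have
$$G(\cdot,\bar u)=\bar u\cdot\int_0^1G_\xi(\cdot,s\bar u)\,ds,\qquad
D_\Sigma\big(G(\cdot,\bar u)\big)=G_X(\cdot,\bar u)+G_\xi(\cdot,\bar u)D_\Sigma\bar u,$$
where $D_\Sigma$ is the tangential gradient, and
$\|G(\cdot,\bar u)\|_{C^1}+\|G_X(\cdot,\bar u)\|_{C^1}\le C_\eta\omega$. It follows that
\begin{equation}\label{G}
\begin{aligned}
\|G(\cdot,\bar u)\|_{W^{2-1/p,p}}+\|\bar mG_\xi(\cdot,\bar u)\|_{W^{1-1/p,p}}
&\le C\beta M+C_\eta\omega,\\
\|G(\cdot,\bar u)\|_{H^{1/2}}+\|\bar mG_\xi(\cdot,\bar u)\|_{H^{-1/2}}&\le C\beta\delta.
\end{aligned}
\end{equation}

\noindent\textbf{Step 2.} \emph{The fixed point.} Let $\mathcal T(\bar u,\bar m)=(u,m)$ be
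the solution of \eqref{lin_prob} with displacement $u_D$, body force
$f+\dv N(\cdot,D\bar u)$, and
$$h=-N(\cdot,D\bar u)\nu+\bar mG_\xi(\cdot,\bar u),\qquad\varphi=\Psi+G(\cdot,\bar u).$$
Theorem \ref{lame}, \eqref{N} and \eqref{G} give, for $\eps_0\le1$,
$$\|(u,m)\|_{\rm s}\le C_4+C(\omega+\beta)M+C_\eta\omega,$$
where $C_4$ depends only on $\Omega,W,\Psi,p$.

The terms containing $N$ contribute $-\int_\Omega N:Dv$ to the functional
$\mathcal F(v)$. Since $\Psi\ge0$ on $\Sigma$, the pair $(0,0)$ solves \eqref{lin_prob}
with zero loads and $\varphi=\Psi$. Comparing with it by \eqref{stability}, we get
$$\|(u,m)\|_{\rm w}\le C\eps_0+C(\omega+\beta)\delta.$$
Take $M=C_4+1$. Choose $\eta$ small, then $\delta$ small, and finally $\eps_0$ small. The
two estimates show that $\mathcal T(\mathcal B)\subset\mathcal B$. We may also arrange that
$\omega\le\omega_0$ and $\omega\ll c_\eta$.

Convergence in $\mathcal B$ for $\|\cdot\|_{\rm w}$ implies convergence in $C^1\times C$.
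So $\mathcal T$ is continuous for $\|\cdot\|_{\rm w}$, by \eqref{stability}. Schauder's
theorem gives a fixed point $(u,m)\in\mathcal B$.

\noindent\textbf{Step 3.} \emph{The contact conditions.} The fixed point satisfies the
first two equations of \eqref{main_prob}. On $\Sigma$,
\begin{gather*}
\varphi-u\cdot\nu=\chi\,\Psi(X+u)+(1-\chi)(\Psi-u\cdot\nu),\\
W_F(X,I+Du)\nu=-m\nu+m\chi\,\big(D\Psi(X+u)+\nu\big).
\end{gather*}
Where $\chi=1$, the boundary conditions of \eqref{lin_prob} are therefore exactly those of
\eqref{main_prob}. Where $\chi<1$, both $\Psi(X+u)$ and $\Psi-u\cdot\nu$ are positive by
\eqref{gap}. There $\varphi-u\cdot\nu>0$, so $m=0$, and the conditions of
\eqref{main_prob} hold as well.
\end{proof}

The last step uses the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. For
related arguments without contact see \cite{DNP,NS}.

\begin{proof}[Proof of Theorem \ref{main}]
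Let $(u,m)$ be given by Lemma \ref{existence}, with $\omega_0\le r_0/2$ to be chosen. For
$|F-I|\le\omega_0$ and any matrix $Z$, set
$$\mathcal R(F,Z)=W(X,F+Z)-W(X,F)-W_F(X,F):Z.$$
We claim that
\begin{equation}\label{remainder}
\mathcal R(F,Z)\ge\frac{c_0}2\dist^2(I+Z,SO(3))-C\omega_0|Z|^2.
\end{equation}
If $|Z|\le r_0/2$, Taylor's formula gives
$$\mathcal R(F,Z)\ge\mathcal R(I,Z)-C\omega_0|Z|^2=W(X,I+Z)-C\omega_0|Z|^2,$$
and we use \eqref{W}. If $|Z|>r_0/2$, we use \eqref{W} together with
$W(X,F)\le C\omega_0^2$, $|W_F(X,F)|\le C\omega_0$ and
$$\dist^2(F+Z,SO(3))\ge\tfrac12\dist^2(I+Z,SO(3))-\omega_0^2.$$
This proves \eqref{remainder}.

Now let $u+v\in\mathcal K$, so that $v=0$ on $\Sigma_D$. Testing \eqref{main_prob} with $v$
gives
$$E(u+v)-E(u)=\int_\Omega\mathcal R(I+Du,Dv)+\int_\Sigma m\,D\Psi(X+u)\cdot v.$$
Where $m>0$ we have $\Psi(X+u)=0$, and therefore
$0\le\Psi(X+u+v)\le D\Psi(X+u)\cdot v+C|v|^2$. So the boundary integral is at least
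$-C\omega_0\|v\|^2_{H^1}$.

Let $\mathcal D=\|\dist(I+Dv,SO(3))\|_{L^2(\Omega)}$. By \cite[Theorem 3.1]{FJM} there is
$R\in SO(3)$ with $\|I+Dv-R\|_{L^2}\le C\mathcal D$. By the Poincar\'e and trace
inequalities, and because $v=0$ on $\Sigma_D$, there is $a\in\R^3$ with
$\|(I-R)X-a\|_{L^2(\Sigma_D)}\le C\mathcal D$. The closed surface $\Sigma_D$ lies in no
plane, so $|I-R|\le C\mathcal D$. Hence $\|v\|_{H^1}\le C\mathcal D$. With
\eqref{remainder} we obtain
$$E(u+v)-E(u)\ge(c-C\omega_0)\|v\|_{H^1}^2,$$
where $c,C>0$ do not depend on $\omega_0$. For small $\omega_0$, $u$ is therefore the
unique minimizer, and (1) holds.

It remains to prove (2). Since $\Omega$ is smooth and connected,
$|u(X)-u(X')|\le C\omega_0|X-X'|$ on $\overline\Omega$. So for small $\omega_0$ the map
$X+u$ is an orientation preserving $C^1$ embedding. By \eqref{tangent}, $\Sigma_0$ has a
fixed neighborhood in $\overline\Omega$, made of inner normal segments issuing from
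$\Sigma$, on which the derivative of $\Psi$ along these segments is at least $1/2$. For
small $\omega_0$ the function $\Psi(X+u)$ also increases along them. It is nonnegative on
$\Sigma$, and hence on the whole neighborhood. On the rest of $\overline\Omega$ the
function $\Psi$ has a positive lower bound, so $\Psi(X+u)>0$ there if $\omega_0$ is small.
\end{proof}

\begin{remark}
By (2), $u$ remains the unique minimizer if $\mathcal K$ is restricted to deformations that
are injective or keep the whole body outside the obstacle. Isotropy was used only to make
the principal symbol of $\mathcal N^{-1}$ a Riemannian norm. We do not treat general
anisotropic materials, unclamped bodies or large loads.
\end{remark}

\end{document}
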